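\documentclass[11pt,leqno,fleqn]{article}
\usepackage{amsmath,amssymb}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\oC}{\mathbb{C}}
\newcommand{\oZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\kop}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\stm}[2]{\vspace{4mm}\noindent{\bf #1.} {\it #2}}
\newcommand{\cl}[2]{\vspace{4mm}\noindent{\em Claim #1.} {\it #2}}
\newcommand{\pf}{\vspace{3mm}\noindent{\bf Proof.}\ }
\newcommand{\pfcl}{\vspace{3mm}\noindent{\em Proof.}\ }
\newcommand{\bx}{\hspace*{\fill}$\blacksquare$\par\addvspace{4mm}}
\newcommand{\obx}{\hspace*{\fill}$\Box$\par\addvspace{4mm}}
\begin{document}

\begin{center}
{\large\bf UNIQUENESS AND ALGEBRAIC INDEPENDENCE OF\\ LIE ALGEBRA KNOT INVARIANTS}
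\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\small
{\bf Abstract.}
A simple Lie algebra, a nontrivial irreducible representation, and a nonzero complex number that is not a root of unity together define a complex-valued knot invariant. We prove that all these invariants are algebraically independent. In particular, each of them determines its Lie algebra, its representation, and its parameter.

The proof shows more generally that, under a nondegeneracy condition, the knot invariant of one simple object of a ribbon category determines the fusion rules and all colored link invariants of the category it generates, up to an abelian normalization. We also answer Schrijver's question whether a Lie algebra weight system determines its Lie algebra and representation.

}

\section*{1. Introduction}

We first state the results, assuming some acquaintance with quantum invariants and weight systems (cf.\ [2], [19]). The definitions are collected in Section 2.

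Schrijver [18] characterized the weight systems $\varphi_\g^\rho$ that come from a representation $\rho$ of a metrized Lie algebra $\g$, by the ranks of their connection matrices. He asked to what extent $\g$ and $\rho$ are determined by $\varphi_\g^\rho$. He also stressed that his method needs several Wilson loops, that is, links rather than knots. We show that the Lie algebra and an irreducible representation can be recovered from knots alone. No expansion in a formal parameter is needed: one numerical value of the quantum parameter suffices.

Call $(\g,\lambda,t)$ a {\em triple} if $\g$ is a simple complex Lie algebra, $\lambda\neq0$ is a dominant integral weight, and $t\in\oC^*$ is not a root of unity. Two triples are {\em isomorphic} if they have the same $t$ and some isomorphism of the Lie algebras carries one irreducible representation to the other. Let $j_{\g,\lambda,t}(K)$ be the Reshetikhin--Turaev invariant of the 0-framed knot $K$, normalized to be 1 on the unknot. Our main result (Theorem 2) is:
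\begin{equation}\label{main}
\parbox{0.85\textwidth}{the functions $j_{\g,\lambda,t}$ on the set of knots, one for each isomorphism class of triples, are algebraically independent over $\oC$.}
\end{equation}
So no polynomial identity, valid for all knots, relates the colored Jones polynomials and their analogues for other simple Lie algebras. This remains so if each polynomial is evaluated at its own point, away from roots of unity.

We derive (\ref{main}) from a theorem on arbitrary semisimple ribbon categories. Call a simple object {\em invisible} if its normalized invariant is 1 on every framed knot. Suppose the unit is the only invisible simple summand of the tensor powers of $X\otimes X^*$. Then the knot invariant of $X$ determines its link invariant, the fusion rules of the category it generates, and all colored link invariants of that category, up to an abelian normalization (Theorem 1). If $X\otimes X^*$ generates a fusion category, that category itself is determined. The hypothesis holds for all products of quantum groups away from roots of unity. It also holds for every ribbon fusion category in which no nontrivial simple object has both integer dimension and twist 1.

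For weight systems we obtain the following answer to Schrijver's question (Theorem 3). The multiloop weight system determines a faithful completely reducible representation of a metrized Lie algebra. If the representation is irreducible, one-loop diagrams already determine it.

Some hypothesis is needed in each of these statements. The Jones polynomial of every knot is 1 at a primitive cube root of unity; see [15] for less obvious coincidences at roots of unity. In the Drinfeld double of a nonabelian $p$-group, take a noncentral conjugacy class with the trivial representation of its centralizer. This object has the knot invariant of the unit, since nilpotent quotients of knot groups are cyclic. Finally, the $\mathfrak{sl}(3)$-modules $V\oplus V$ and $V\oplus V^*$, with $V=\oC^3$, agree on one-loop diagrams.

The closest earlier result that we know is that of Kodiyalam and Raghavan [9]. They recover a semisimple Lie algebra of given dimension from the weight system of its adjoint representation, with the Killing form as metric. The reconstruction theorems of Kazhdan and Wenzl [7] and their successors, such as [14], start from fusion rules; here the fusion rules are part of the conclusion. For unitary categories, the step from a {\em link} invariant to a category is standard, by positivity and the Galois theory of M\"uger [16]. We assume no positivity. The question which link invariants distinguish modular categories is studied in [1].

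The proof rests on one device. In a modular category, a loop carrying the Kirby color projects any object onto its trivial part. We obtain this projection by tying a linear combination of knots into the strands. That needs no finiteness, and it creates no new link component. The projection lets us reduce links to knots, and lets us write sums over dual bases of morphism spaces as link invariants. A counting argument in the style of Lov\'asz [13] then recovers the fusion rules; idempotents are used as in the theory of connection matrices [4]. The idea of separating fusion categories by invariant theory and Ocneanu rigidity is taken from Hagge and Titsworth [5].

Our results do not cover Lie superalgebras, and they do not classify the coincidences at roots of unity. They also leave untouched the harder question of what these invariants know about a knot, such as whether Vassiliev invariants detect orientation (cf.\ [10]).

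\section*{2. Preliminaries}

\kop{Ribbon categories}
All ribbon categories are $\oC$-linear and semisimple, with finite-dimensional morphism spaces and simple unit $\one$. Links are framed and oriented. We write $J$ for the invariant of colored links and closed ribbon graphs [19]. It is multiplicative under split union, and reversing a component amounts to dualizing its color.

A simple object $Y$ has a dimension $d_Y\neq0$ and a twist $\theta_Y\in\oC^*$. For a knot $K$ put
\[
j_Y(K):=J(K;Y)/d_Y .
\]
This is the scalar by which $K$, cut open to a long knot, acts on $Y$. Hence $j_Y(K\#K')=j_Y(K)j_Y(K')$. On an arbitrary object $Z$, the long knot acts by $j_Y(K)$ on each simple summand $Y$. If $Z=Z_1\otimes\cdots\otimes Z_k$, this is also the action of the $k$-fold parallel of the long knot, which is a string link.

We call $Y$ {\em invisible} if $j_Y(K)=1$ for all framed knots $K$. In particular an invisible object has twist 1.

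\kop{Normalization}
Let $X$ be a simple object of a ribbon category $\CC$. Let $\CC_0$ be the full subcategory of direct sums of summands of tensor powers of $X\otimes X^*$.

For $\varepsilon=\pm1$, give the category of $\oZ$-graded vector spaces the ribbon structure in which the line $E$ of degree 1 has dimension $\varepsilon$ and twist $\theta_X^{-1}$. Let $\NN(X,\varepsilon)$ be the full ribbon subcategory generated by $X\boxtimes E$ in the Deligne product of these two categories. We denote its generator again by $X$.

The category $\NN(X,\varepsilon)$ is $\oZ$-graded, and its part of degree 0 is $\CC_0$. Its generator has twist 1, and has the same normalized invariant as before on 0-framed knots. Changing $\varepsilon$ multiplies the link invariant of $X$ by $-1$ for each component.

A {\em word} $s$ is a finite sequence of signs, and $X^s$ is the corresponding tensor product of copies of $X$ and $X^*$. Every simple object of $\NN(X,\varepsilon)$ is a summand of some $X^s$.

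\kop{Characters}
A {\em character} of a commutative monoid is a unital homomorphism to $(\oC,\cdot)$. By Dedekind's lemma,
\begin{equation}\label{ded}
\text{distinct characters are linearly independent.}
\end{equation}
In particular, if $\Gamma$ is a subgroup of $\oC^*$, the functions $k\mapsto\sum_{z\in\Gamma}a_zz^k$ on $\oZ_+$ (finite sums) form a ring isomorphic to the group ring $\oC[\Gamma]$. If $\Gamma$ is torsion-free, it can be totally ordered, and so each unit of this ring has only one nonzero coefficient.

\kop{Quantum groups}
Let $\g$ be simple. Normalize the invariant form so that short roots have square length 2, and let $\delta$ be half the sum of the positive roots. Choose $\hbar$ with $e^{2\hbar}=t$, where $t$ is not a root of unity, and write $q^x:=e^{\hbar x}$.

The finite-dimensional $U_q(\g)$-modules of type 1 form a ribbon category with the fusion rules of $\g$. The simple module $V_\nu$ has twist $q^{(\nu,\nu+2\delta)}$ and dimension $D(\nu)$, where
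\[
D(x):=\prod_{\alpha>0}\frac{q^{(x+\delta,\alpha)}-q^{-(x+\delta,\alpha)}}{q^{(\delta,\alpha)}-q^{-(\delta,\alpha)}} .
\]
For 0-framed $K$, the number $j_{V_\lambda}(K)$ is a Laurent polynomial in $t$, by L\^e [11]. It defines $j_{\g,\lambda,t}(K)$, and depends only on the isomorphism class of the triple.

For coprime $p,r\geq1$, let $T_{p,r}$ be the torus knot with framing $pr$. Let $m_\nu(\mu)$ be the multiplicity of the weight $\mu$ in $V_\nu$. The formula of Rosso and Jones [17], combined with Weyl's character formula, reads
\begin{equation}\label{rj}
J(T_{p,r};V_\nu)=\sum_\mu m_\nu(\mu)\,D(p\mu)\,q^{\,r(p(\mu,\mu)+2(\mu,\delta))}.
\end{equation}

We shall also use the following theorem ([6] Theorem 1.2, going back to McMullen and Handelman):
\begin{equation}\label{klv}
\parbox{0.85\textwidth}{each isomorphism between the Grothendieck semirings of two connected reductive complex groups is induced by an isomorphism of the groups.}
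\end{equation}

\kop{Weight systems}
Let $\rho:\g\to\gl(n)$ be a representation of a metrized Lie algebra, and let $b_1,\ldots,b_k$ be an orthonormal basis of $\g$. The weight system $\varphi_\g^\rho$ is the partition function of the tensor
\[
R(\g,\rho):=\sum_a\rho(b_a)\otimes\rho(b_a)\in S^2(\gl(n)).
\]
Two facts are recalled in [18]. The partition functions of multiloop chord diagrams span the $\GL(n)$-invariant polynomials on $S^2(\gl(n))$. If $\rho$ is faithful, then $R(\g,\rho)$ determines the subalgebra $\rho(\g)$ together with its metric.

\section*{3. Theorems and proofs}

\stm{Theorem 1}{Let $X$ and $X'$ be simple objects of ribbon categories $\CC$ and $\CC'$. Suppose that $\one$ is the only invisible simple object of $\CC_0$ and of $\CC'_0$. Then the following are equivalent:
\begin{itemize}
\item[\rm(i)] $j_X(K)=j_{X'}(K)$ for each 0-framed knot $K$;
\item[\rm(ii)] for some $\varepsilon$, the generators of $\NN(X,1)$ and $\NN(X',\varepsilon)$ have the same link invariant;
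\item[\rm(iii)] for some $\varepsilon$, there is a bijection between the simple objects of $\NN(X,1)$ and of $\NN(X',\varepsilon)$ that sends $X$ to $X'$ and preserves degrees, fusion multiplicities, and the invariants of all colored links.
\end{itemize}
If these conditions hold and $\CC_0$ is a fusion category, then $\CC_0$ and $\CC'_0$ are equivalent as ribbon categories.}

\pf
Clearly (iii)$\Longrightarrow$(ii)$\Longrightarrow$(i). Put $\NN:=\NN(X,1)$ and $\NN':=\NN(X',\varepsilon)$, with $\varepsilon$ to be chosen. Primes indicate data in $\NN'$.

For an object $Z$, let $e_Z\in\End(Z)$ be the projection onto the sum of the trivial summands. So
\begin{equation}\label{proj}
e_Z=\sum_kv_k\circ v^k\quad\text{and}\quad\tr(e_Z)=\dim\Hom(\one,Z),
\end{equation}
where $(v_k)$ and $(v^k)$ are dual bases of $\Hom(\one,Z)$ and $\Hom(Z,\one)$.

\cl{1}{Given finitely many objects of degree 0 in $\NN$ and in $\NN'$, there is one linear combination $P$ of long knots that acts as $e_Z$ on each of these objects $Z$.}

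\pfcl
For each nontrivial simple summand $Y$ of the given objects, choose a knot $K_Y$ with $j_Y(K_Y)\neq1$. Let $O$ be the trivial long knot. Let $P$ be the connected sum, over all these $Y$, of
\[
\frac{K_Y-j_Y(K_Y)\,O}{1-j_Y(K_Y)} .
\]
Then $P$ acts as 1 on $\one$ and as 0 on each $Y$.
\obx

\cl{2}{{\rm(i)} implies {\rm(ii)}.}

\pfcl
Let $d$ and $d'$ be the dimensions of the generators. Take $P$ for $X\otimes X^*$ and $X'\otimes X'^*$. Its 2-fold parallel is a linear combination $\sum_ia_iS_i$ of string links. Let $C$ be the tangle consisting of a cap followed by a cup. As $X$ is simple, $C$ acts on $X\otimes X^*$ as $d\cdot e_{X\otimes X^*}$, and similarly for $X'$.

Let $L$ be a link with $k\geq2$ components. After an isotopy, $L$ contains $C$ with the cap and the cup on different components. Replacing $C$ by $S_i$ joins these two components, and gives a link $L_i$ with $k-1$ components. Now
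\[
J(L)=d\sum_ia_iJ(L_i)\quad\text{and}\quad J'(L)=d'\sum_ia_iJ'(L_i).
\]
By induction,
\begin{equation}\label{norm}
J(L)/d^{\,k}=J'(L)/d'^{\,k}
\end{equation}
for each link $L$ with $k$ components. The case $k=1$ is (i), since both generators have twist 1.

Next, $\sum_ia_iS_i$ has trace 1 in both categories, by (\ref{proj}). The closure of each $S_i$ has two components. So by (\ref{norm}) there is a number $x$ with $d^2x=1=d'^2x$. Hence $d'=\pm d$. Choose $\varepsilon$ so that $d'=d$. Then (\ref{norm}) gives (ii).
\obx

From now on we assume (ii). A {\em paired graph} is a closed colored ribbon graph whose coupons are grouped into pairs, as follows. In each pair, one coupon has no inputs and has output $Z$, and the other has input $Z$ and no outputs. Here $Z$ has degree 0, and is given at both coupons by the same sequence of colors and orientations. The {\em value} of the graph is found by labeling each pair with $v_k$ and $v^k$ as in (\ref{proj}), and summing over $k$, independently for each pair.

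\cl{3}{Let a paired graph be colored once in $\NN$ and once in $\NN'$. Then there is one linear combination of links that, with the induced colorings, gives both values.}

\pfcl
A coupon with edges on one side only can be moved anywhere by an isotopy that drags its edges along. So we can place the two coupons of each pair directly above each other. By (\ref{proj}), they then form the projection $e_Z$. Replace it by the parallel of $P$, with $P$ chosen by Claim 1 for all pairs and both colorings.
\obx

In particular, by (ii),
\begin{equation}\label{paired}
\parbox{0.85\textwidth}{a paired graph has the same value when all its edges are colored $X$ as when they are all colored $X'$.}
\end{equation}

For a word $s$, let $I_s$ and $I'_s$ be the sets of isomorphism classes of simple summands of $X^s$ and $X'^s$.

\cl{4}{Let $s_1,\ldots,s_r$ be words. Let $L$ be a link in which each component carries a label from $\{1,\ldots,r\}$. Then
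\[
\sum_{y\in I_{s_1}\times\cdots\times I_{s_r}}J(L;y)
=\sum_{y'\in I'_{s_1}\times\cdots\times I'_{s_r}}J'(L;y'),
\]
where the components with label $a$ are colored $y_a$ or $y'_a$, respectively. Moreover, $|I_s|=|I'_s|$ for each word $s$.}

\pfcl
Fix a word $s$, and put $A:=\End(X^s)$ and $A':=\End(X'^s)$. The algebra $A$ is a product of matrix algebras, one for each $Y\in I_s$. Let $m_Y$, $p_Y$, and $E^Y_{ij}$ be the size, the central idempotent, and the matrix units of the factor belonging to $Y$. If $(a_k)$ and $(a^k)$ are dual bases of $A$ for the form $\tr(ab)$, then
\[
\omega:=\sum_ka_k\otimes a^k=\sum_Yd_Y^{-1}\sum_{i,j}E^Y_{ij}\otimes E^Y_{ji}.
\]

Call two tensors, in $A^{\otimes k}$ and in $A'^{\otimes k}$, {\em matched} if they are obtained from $1,\omega$ and from $1,\omega'$ by the same sequence of operations. The operations allowed are linear combinations, tensor products, permutations of factors, and multiplication of two factors. We say that a tensor is matched if it is matched with the tensor given by the same formula in $A'$.

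Identify $A$ with $\Hom(\one,X^s\otimes(X^s)^*)$ and with its dual space, by bending strands. Then each copy of $\omega$ is a pair of coupons in a paired graph. So, by (\ref{paired}), inserting matched tensors into the components of a cabled link gives equal values in $\NN$ and $\NN'$.

The following tensors are matched:
\[
c:=\sum_ka_ka^k=\sum_Y\frac{m_Y}{d_Y}\,p_Y,\qquad
\eta:=\sum_{k,l}a_la_ka^l\otimes a^k=\sum_Yd_Y^{-2}\,p_Y\otimes p_Y .
\]
So is the product $u:=\sum_Yd_Y^{-2}p_Y$ of the two factors of $\eta$. Any function of a matched central element is matched, as we can interpolate it by one polynomial on the spectra in $A$ and in $A'$. Hence $u^{-1}$ is matched, and so are
\[
(u^{-1}\otimes1)\eta=\sum_Yp_Y\otimes p_Y\quad\text{and}\quad c^2u^{-1}=\sum_Ym_Y^2\,p_Y .
\]
Since the $m_Y$ are positive, also $w:=\sum_Ym_Y^{-1}p_Y$ is matched. By multiplying these tensors we see that $\sum_Y(p_Y/m_Y)^{\otimes k}$ is matched for each $k\geq1$.

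A component colored $X^s$ and carrying the coupon $p_Y/m_Y$ is equivalent to a component colored $Y$. This gives the asserted equality if each label occurs in $L$. Finally, $\tr(cw^2)=|I_s|$, and so $|I_s|=|I'_s|$. This takes care of labels that do not occur.
\obx

\cl{5}{{\rm(iii)} holds.}

\pfcl
Fix $N$. Choose a list of words $s_1,\ldots,s_r$ in which each word $s$ of length at most $N$ occurs $|I_s|$ times. Choose $y\in I_{s_1}\times\cdots\times I_{s_r}$ so that, at the positions where $s$ occurs, $y_a$ runs through $I_s$.

The links with labeled components form a commutative monoid under split union, and each tuple of colors defines a character of it. By Claim 4 and (\ref{ded}), there is a tuple $y'$ with
\begin{equation}\label{same}
J(L;y)=J'(L;y')\quad\text{for each labeled link $L$.}
\end{equation}

Let $Z$ be a tensor product of some of the $y_a$ and their duals, and let $Z'$ be the corresponding product in $\NN'$. If their degree is not 0, neither contains $\one$. If it is 0, then Claim 1, (\ref{proj}), and (\ref{same}) give
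\[
\dim\Hom(\one,Z)=\dim\Hom(\one,Z').
\]
Taking $Z=y_a\otimes y_b^*$ shows that $y_a\mapsto y'_a$ is well-defined and injective. As $|I_s|=|I'_s|$, it maps $I_s$ bijectively to $I'_s$ for each $s$ of length at most $N$. Taking $Z=y_a\otimes y_b\otimes y_c^*$ shows that it preserves fusion multiplicities.

For each $N$ there are only finitely many such bijections, and those for $N+1$ restrict to those for $N$. So K\"onig's lemma gives a bijection as in (iii).
\obx

Finally, let $\CC_0$ be a fusion category. Identify the simple objects of $\CC_0$ and $\CC'_0$ by (iii), and choose linear identifications of the spaces $\Hom(c,a\otimes b)$. The matrices of the associator, the braiding, and their inverses then give two points $x$ and $x'$ in the affine variety of solutions of the pentagon and hexagon equations. The group $\prod_{a,b,c}\GL(\Hom(c,a\otimes b))$ acts on this variety, and points in the same orbit define equivalent braided categories.

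By the first fundamental theorem of invariant theory, the invariant polynomials are spanned by the complete contractions of these matrices. Up to a monomial in the dimensions of the simple objects, each matrix entry is the invariant of a closed ribbon graph. So, up to such a monomial, each complete contraction is the value of a paired graph. By Claim 3 and (iii), it takes the same value at $x$ and $x'$. Hence the closures of the two orbits have a common point $y$.

The category defined by $y$ is rigid. Indeed, rigidity of $a$ says that the entries of the associator of $(a,a^*,a)$ and of its inverse, between the channels through $\one$, are nonzero; and the product of these two entries is an invariant polynomial. By Ocneanu rigidity [3], a braided fusion category has no nontrivial deformations, so the orbit of $y$ is open in the variety. It therefore contains both $x$ and $x'$. The resulting braided equivalence induces our bijection on simple objects, and so preserves twists.
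\bx

\stm{Corollary}{In a ribbon fusion category, each invisible simple object has integer dimension. So the hypothesis of Theorem 1 holds for $\CC_0$ if it is a fusion category in which no nontrivial simple object has both integer dimension and twist 1.}

\pf
Let $Y$ be invisible, of dimension $d$, and let $r$ be a prime. Consider the braid $\beta=\sigma_1\cdots\sigma_{r-1}$, acting on $Y^{\otimes r}$. Since $\theta_Y=1$, its $r$-th power is the twist of $Y^{\otimes r}$. So $\beta$ is diagonalizable. Let $D_z$ be the categorical dimension of its $z$-eigenspace; this is an algebraic integer.

If $r$ does not divide $k$, the closure of $\beta^k$ is a knot. Hence $g(k):=\sum_zD_zz^k-d$ vanishes for such $k$. So $g(k)=\zeta^kg(k)$ for all $k$, where $\zeta=e^{2\pi i/r}$. By (\ref{ded}), the coefficients of $g$ are invariant under $z\mapsto\zeta z$. Therefore $g(0)=d^{\,r}-d$ is $r$ times an algebraic integer.

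By Chebotarev's theorem, each automorphism of the Galois closure of $\mathbb{Q}(d)$ is a Frobenius element at infinitely many primes. So it fixes $d$ modulo infinitely many primes, and hence fixes $d$. Thus $d\in\oZ$.
\bx

We now turn to quantum groups.

\stm{Theorem 2}{The functions $j_{\g,\lambda,t}$, one for each isomorphism class of triples, are algebraically independent over $\oC$.}

\pf
Each monomial in these functions is a character of the monoid of knots under connected sum. By (\ref{ded}), it suffices to show that different monomials are different functions.

The monomial $\prod_{i=1}^mj_{\g_i,\lambda_i,t_i}$, where triples may repeat, is the invariant $j_X$ of the simple object $X=V_{\lambda_1}\boxtimes\cdots\boxtimes V_{\lambda_m}$. This object lies in the Deligne product $\CC$ of the $m$ quantum group categories. We first check the hypothesis of Theorem 1.

\cl{6}{The unit is the only invisible simple object of $\CC$.}

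\pfcl
Suppose that $Y=V_{\nu_1}\boxtimes\cdots\boxtimes V_{\nu_m}$ is invisible and that, say, $\nu:=\nu_1\neq0$. Then
\begin{equation}\label{const}
\prod_iJ(T_{p,r};V_{\nu_i})=d_Y\neq0\quad\text{for all coprime $p,r\geq1$.}
\end{equation}

Consider (\ref{rj}) for the first factor, with exponents $e(\mu):=p(\mu,\mu)+2(\mu,\delta)$. Fix $p$ so large that $e(\mu)$ determines both $(\mu,\mu)$ and $(\mu,\delta)$, as $\mu$ ranges over the weights of $V_\nu$. Let $\nu^-$ be the lowest weight. The weights $\nu$ and $\nu^-$ are the unique maximizer and the unique minimizer of $(\mu,\delta)$. So each of the two distinct exponents $e(\nu)$ and $e(\nu^-)$ occurs for one weight only. We may also assume that $(p\nu^-+\delta,\alpha)\neq0$ for each root $\alpha$. Then $D(p\nu)$ and $D(p\nu^-)$ are nonzero, as $t_1$ is not a root of unity.

Let $\Gamma\subset\oC^*$ be the group generated by the numbers $q^{e(\mu)}$, for all weights of all $m$ factors. Let $N$ be the order of its torsion subgroup, and take $r=1+pNk$ with $k\in\oZ_+$. As a function of $k$, each factor in (\ref{const}) belongs to the group ring of the torsion-free group $\Gamma^{pN}$. By (\ref{const}), each factor is a unit.

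However, within the first factor, different exponents give different elements of $\Gamma^{pN}$, again because $t_1$ is not a root of unity. So the first factor has at least two nonzero coefficients, a contradiction.
\obx

Now suppose that two monomials, given by $X$ and $X'$, agree on all knots. By Theorem 1, there is an isomorphism between the Grothendieck semirings of $\NN(X,1)$ and $\NN(X',\varepsilon)$ that sends $X$ to $X'$. It preserves dimensions and twists, since these are determined by the invariants of framed unknots.

Let $V$ be the classical representation of $\bigoplus_i\g_i$ with highest weight $(\lambda_1,\ldots,\lambda_m)$. Let $G$ be the connected reductive subgroup of $\GL(V)$ whose Lie algebra is spanned by $\bigoplus_i\g_i$ and the scalars. The semiring of $\NN(X,1)$ is that of $G$, with $X$ corresponding to $V$. Define $G'$ and $V'$ in the same way. By (\ref{klv}), our isomorphism is induced by an isomorphism of $G$ with $G'$ that carries $V$ to $V'$. So, after renumbering and applying isomorphisms, $\g_i=\g'_i$ and $\lambda_i=\lambda'_i$ for all $i$.

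It remains to show $t_i=t'_i$. Fix $i$ and omit it from the notation. For dominant $\mu$ in the root lattice $Q$ of $\g$, the object $V_\mu$ belongs to $\CC_0$, and our bijection sends it to $V'_\mu$. Since
\[
\theta_{V_{\mu+\nu}}=t^{(\mu,\nu)}\,\theta_{V_\mu}\theta_{V_\nu},
\]
we get $t^{(\mu,\nu)}=t'^{(\mu,\nu)}$ for all $\mu,\nu\in Q$. These inner products generate $\oZ$, unless $\g=\mathfrak{so}(2n+1)$ with $n\geq1$, when they generate $2\oZ$. In that case $t'=\pm t$. The vector representation then belongs to $\CC_0$ and has dimension $1+S(t)$, where
\[
S(t):=t^{1-2n}\,\frac{t^{4n}-1}{t^2-1}.
\]
As $S(-t)=-S(t)\neq0$, equality of dimensions forces $t'=t$.
\bx

By specializing the variable, it follows that the Laurent polynomials $j_{\g,\lambda,t}$, viewed as functions from knots to $\oC(t)$, are algebraically independent over $\oC(t)$. We end with the question from [18].

\stm{Theorem 3}{Let $\rho$ and $\rho'$ be faithful completely reducible representations of metrized Lie algebras $\g$ and $\g'$. Suppose that one of the following holds:
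\begin{itemize}
\item[\rm(a)] $\varphi_\g^\rho=\varphi_{\g'}^{\rho'}$ on all multiloop chord diagrams;
\item[\rm(b)] $\rho$ and $\rho'$ are irreducible, and $\varphi_\g^\rho=\varphi_{\g'}^{\rho'}$ on all one-loop chord diagrams.
\end{itemize}
Then some isometric isomorphism $\g\to\g'$ carries $\rho$ to a representation equivalent to $\rho'$.}

\pf
The Lie algebra $\g$ is reductive. It is the orthogonal sum of its center $\mathfrak z$ and its simple ideals $\g_i$. Put $\mathfrak s:=\bigoplus_i\g_i$. The vertexless loop shows that $\rho$ and $\rho'$ have the same dimension $n$.

Assume (a). All $\GL(n)$-invariant polynomials then agree at $R:=R(\g,\rho)$ and $R':=R(\g',\rho')$. Invariant polynomials separate closed orbits, and $R$ determines $\rho(\g)$ with its metric. So it suffices to show that the orbit of $R$, and likewise that of $R'$, is closed.

Decompose $\oC^n$ into irreducible $\g$-modules. Choose a Hermitian inner product for which these are orthogonal, and which is invariant under a compact form $H$ of the simply connected group of $\mathfrak s$. Then $\rho(\mathfrak s)$ is closed under taking adjoints, while $\mathfrak z$ acts by a scalar on each summand. Write $B_a:=\rho(b_a)$. For $M\in\gl(n)$,
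\[
\langle M\cdot R,R\rangle=\tr(M\mu),\quad\text{where}\quad
\mu:=2\sum_{a,c}\langle B_a,B_c\rangle\,[B_a,B_c^*].
\]
Each commutator here lies in $\rho(\mathfrak s)$. Moreover, $\mu$ is $H$-invariant, because $R$ and the inner product are. As $\mathfrak s$ has trivial center, $\mu=0$. By the theorem of Kempf and Ness [8], a vector with vanishing moment map has a closed orbit.

Assume (b). Now $\dim\mathfrak z\leq1$, and $\mathfrak s$ acts by a tensor product of irreducible modules with highest weights $\lambda_i\neq0$. Let the metric on $\g_i$ be $s_i^{-1}$ times the form of Section 2.

Composing the weight system with the Kontsevich integral gives the Reshetikhin--Turaev invariant [12]. On 0-framed knots the center does not contribute, and the normalized invariant is the power series
\[
\prod_ij_{\g_i,\lambda_i,e^{s_ih}}(K).
\]
This is an entire function of $h$, and by (b) it equals the corresponding function for $\rho'$. Choose $h$ outside a countable set, so that none of the numbers $e^{s_ih}$ and $e^{s'_ih}$ is a root of unity, and different exponents give different numbers. By Theorem 2, the families $(\g_i,\lambda_i,s_i)$ and $(\g'_i,\lambda'_i,s'_i)$ agree up to order and isomorphism.

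Finally, the diagram with one chord has value $n\bigl(\sum_is_i(\lambda_i,\lambda_i+2\delta_i)+\gamma\bigr)$. Here $\gamma=0$ if $\mathfrak z=0$. Otherwise $\gamma\neq0$ is the square of the scalar by which a unit vector of $\mathfrak z$ acts. So $\gamma=\gamma'$, which identifies the centers with their metrics and their actions.
\bx

\section*{References}
{\small
\begin{itemize}
\item[{[1]}] P. Bonderson, C. Delaney, C. Galindo, E.C. Rowell, A. Tran, Z. Wang, On invariants of modular categories beyond modular data, {\em Journal of Pure and Applied Algebra} 223 (2019) 4065--4088.
\item[{[2]}] S. Chmutov, S. Duzhin, J. Mostovoy, {\em Introduction to Vassiliev Knot Invariants}, Cambridge University Press, Cambridge, 2012.
\item[{[3]}] P. Etingof, D. Nikshych, V. Ostrik, On fusion categories, {\em Annals of Mathematics} 162 (2005) 581--642.
\item[{[4]}] M.H. Freedman, L. Lov\'asz, A. Schrijver, Reflection positivity, rank connectivity, and homomorphism of graphs, {\em Journal of the American Mathematical Society} 20 (2007) 37--51.
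\item[{[5]}] T. Hagge, M. Titsworth, Geometric invariants for fusion categories, preprint, 2015.
\item[{[6]}] D. Kazhdan, M. Larsen, Y. Varshavsky, The Tannakian formalism and the Langlands conjectures, {\em Algebra \& Number Theory} 8 (2014) 243--256, arXiv:1006.3864.
\item[{[7]}] D. Kazhdan, H. Wenzl, Reconstructing monoidal categories, {\em Advances in Soviet Mathematics} 16, Part 2 (1993) 111--136.
\item[{[8]}] G. Kempf, L. Ness, The length of vectors in representation spaces, in: {\em Algebraic Geometry}, Lecture Notes in Mathematics 732, Springer, Berlin, 1979, pp. 233--243.
\item[{[9]}] V. Kodiyalam, K.N. Raghavan, Picture invariants and the isomorphism problem for complex semisimple Lie algebras, 2004, arXiv:math/0402215.
\item[{[10]}] G. Kuperberg, Odd Vassiliev invariants vanish at four loops, 2026, arXiv:2608.11334.
\item[{[11]}] T.T.Q. L\^e, Integrality and symmetry of quantum link invariants, {\em Duke Mathematical Journal} 102 (2000) 273--306.
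\item[{[12]}] T.T.Q. L\^e, J. Murakami, The universal Vassiliev--Kontsevich invariant for framed oriented links, {\em Compositio Mathematica} 102 (1996) 41--64.
\item[{[13]}] L. Lov\'asz, Operations with structures, {\em Acta Mathematica Academiae Scientiarum Hungaricae} 18 (1967) 321--328.
\item[{[14]}] L. Martirosyan, H. Wenzl, Reconstruction of tensor categories of type $G_2$, 2025, arXiv:2510.09922.
\item[{[15]}] S. Morrison, E. Peters, N. Snyder, Knot polynomial identities and quantum group coincidences, {\em Quantum Topology} 2 (2011) 101--156.
\item[{[16]}] M. M\"uger, Galois theory for braided tensor categories and the modular closure, {\em Advances in Mathematics} 150 (2000) 151--201.
\item[{[17]}] M. Rosso, V.F.R. Jones, On the invariants of torus knots derived from quantum groups, {\em Journal of Knot Theory and its Ramifications} 2 (1993) 97--112.
\item[{[18]}] A. Schrijver, Connection matrices and Lie algebra weight systems for multiloop chord diagrams, 2014, arXiv:1412.6932.
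\item[{[19]}] V.G. Turaev, {\em Quantum Invariants of Knots and 3-Manifolds}, de Gruyter, Berlin, 1994.
\end{itemize}
}

\end{document}
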